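\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ind}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gk}{\kappa}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\dR}{\mathds{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vone}{\mathbf{1}}
\newcommand{\mvn}{\boldsymbol{n}}
\newcommand{\mvgs}{\boldsymbol{\sigma}}
\newcommand{\mvgt}{\boldsymbol{\tau}}
\newcommand{\tp}{^{\intercal}}
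\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\E}{\mathds{E}}
\DeclareMathOperator{\pr}{\mathds{P}}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks[2]

\begin{document}

\title[Three-state Potts spin glass]{Color symmetry in the three-state Potts spin glass\\ at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Potts spin glass with three colors preserves color symmetry at every temperature, including zero. The free energy of a color profile lies below the balanced free energy by at least a multiple of $\beta$ times its squared distance to the uniform profile. The unconstrained model therefore has a Parisi formula with a scalar order parameter, its ground states are asymptotically balanced, and its free energy is superconcentrated for Gaussian disorder. This rules out, for three colors, the ferromagnetic phase that has been expected at low temperature. The proof compares the model with a gauge-invariant spin glass by means of a correlation inequality for the Parisi recursion.
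\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Model and motivation}
In the Potts spin glass of Elderfield and Sherrington~\cite{ES83}, each of $N$ sites takes one of $\gk$ colors, and each pair of equally colored sites contributes a centered random energy. The Hamiltonian prefers no color. A basic question about the phase diagram is whether typical configurations nevertheless use the colors in unequal proportions.

We use the normalization of Dey and Kang~\cite{DK26}. For $\mvgs\in\Sigma_N:=[\gk]^N$ and $\beta>0$, let
\begin{align}\label{eq:H}
H_N(\mvgs):=\frac{\beta}{\sqrt N}\sum_{i<j}J_{ij}A_{ij}(\mvgs),
\qquad A_{ij}(\mvgs):=\gk\ind\{\sigma_i=\sigma_j\}-1 .
\end{align}
The $J_{ij}$ are i.i.d., symmetric, with variance one and finite fourth moment. Write $Z_N(\beta):=\sum_{\mvgs}e^{H_N(\mvgs)}$, and let $\varrho_{N,\beta}$ be the Gibbs measure. The \emph{profile} $p(\mvgs)$ is the vector of color frequencies, and $u:=\gk^{-1}\vone$ is the uniform profile. For a vector $\mvn$ of color counts, set
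\begin{align*}
\Sigma_N^{(\mvn)}:=\{\mvgs:Np(\mvgs)=\mvn\}
\quad\text{and}\quad
Z_N^{(\mvn)}(\beta):=\sum_{\mvgs\in\Sigma_N^{(\mvn)}}e^{H_N(\mvgs)} .
\end{align*}
Let $\mvn^*$ be a count vector whose entries differ by at most one. By a theorem of Bates and Sohn~\cite{BS24}, the balanced free energy for Gaussian disorder,
\begin{align}\label{eq:balanced}
\cP(\beta):=\lim_{N\to\infty}N^{-1}\E\ln Z_N^{(\mvn^*)}(\beta),
\end{align}
exists and is given by a Parisi formula with a scalar order parameter, see~\eqref{eq:BS}. The model \emph{preserves color symmetry} at $\beta$ if $N^{-1}\E\ln Z_N(\beta)\to\cP(\beta)$.

For $\gk=2$ this always holds, by gauge invariance. For $\gk\ge3$ there is no gauge invariance, and two opposite predictions have been made.
\begin{enumerate}[label=\textup{\alph*)},leftmargin=2em,itemsep=1ex]
\item \emph{Symmetry at all temperatures.} This is the ansatz behind the analysis of the glass transition in~\cite{ES83}. It is stated as prediction~(a) in~\cite[Section~1.2]{BS24}, see also~\cite[Remark~3]{Pan18}. Mourrat~\cite{Mou25} disproved it for $\gk\ge58$.
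\item \emph{Ferromagnetism at low temperature.} The variance of $H_N(\mvgs)$ grows with $\norm{p(\mvgs)-u}_2$. After averaging over the disorder, this acts as a ferromagnetic interaction of strength $(\gk-2)\beta^2/2$, which is unbounded in $\beta$. The physics literature accordingly predicts a ferromagnetic phase for every $\gk\ge3$~\cite{ES83,DPR95,CPR12}. Kim~\cite[Open problem~1]{Kim26} asks whether color symmetry breaks at zero temperature for every $\gk\ge3$, and expects that it does.
\end{enumerate}
We decide between these predictions for three colors. In this case color symmetry was known for $\beta^2<\frac43\ln2$~\cite{Kim26}, where the quenched and annealed free energies coincide. We prove it for every $\beta$, and thus throughout the spin glass phase.

\subsection{Main results}
The first result bounds the free energy of every profile, with no finite-size error.

\begin{thm}[Free energy of a profile]\label{thm:profile}
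Let $\gk=3$ and let the disorder be Gaussian. For every $\beta>0$, every $N$ and every count vector $\mvn$,
\begin{align*}
\frac1N\E\ln Z_N^{(\mvn)}(\beta)\le\cP(\beta)-\frac{\beta}{200}\,\Big\Vert\frac{\mvn}{N}-u\Big\Vert_2^2 .
\end{align*}
\end{thm}

The gap is linear in $\beta$, so it survives at zero temperature. It also passes to general disorder.

\begin{thm}[Color symmetry]\label{thm:symmetry}
Let $\gk=3$, with disorder as in~\eqref{eq:H}. For all $\beta>0$ and $\eps>0$, the following hold as $N\to\infty$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item $N^{-1}\ln Z_N(\beta)\to\cP(\beta)$ in $L^2$.
\item With probability tending to one, $\varrho_{N,\beta}\big(\norm{p(\mvgs)-u}_2\ge\eps\big)\le e^{-\beta\eps^2N/400}$.
\item With probability tending to one, every maximizer of $H_N$ satisfies $\norm{p(\mvgs)-u}_2<\eps$. The maxima of $H_N/(\beta N)$ over $\Sigma_N$ and over $\Sigma_N^{(\mvn^*)}$ both converge in probability to $\lim_{b\to\infty}\cP(b)/b$.
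\end{enumerate}
\end{thm}

Dey and Kang~\cite{DK26} show that $\ln Z_N$ has fluctuations of order one at high temperature. Theorem~\ref{thm:profile} implies that for three colors they never reach the order $\sqrt N$.

\begin{thm}[Superconcentration]\label{thm:super}
Let $\gk=3$ and let the disorder be Gaussian. Then $\var(\ln Z_N(\beta))=o(N)$ for every $\beta>0$.
\end{thm}

The restriction to few colors is necessary. This follows from a short high-temperature computation, which we include for comparison. Set
\begin{align*}
\alpha_c(\gk):=\frac{2(\gk-1)\ln(\gk-1)}{\gk(\gk-2)} .
\end{align*}

\begin{prop}[Five or more colors]\label{prop:five}
Let $\gk\ge5$ and let the disorder be Gaussian. Color symmetry fails on the nonempty interval $2/(\gk-2)<\beta^2<\alpha_c(\gk)$.
\end{prop}

\begin{rem}[Scope]\leavevmode
\begin{enumerate}[label=\textup{\alph*)},leftmargin=2em]
\item Symmetry at all temperatures is thus true for $\gk\le3$ and false for $\gk\ge5$. Our method does not decide $\gk=4$.
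\item Theorem~\ref{thm:symmetry} answers the first open problem of~\cite{Kim26} in the negative. For $\gk=3$ the other two are also settled: there is no finite $\beta$ at which the symmetry breaks, and $u$ is the unique optimal profile.
\item Shifting the couplings by $J_0/\sqrt N$ adds $\frac32\beta J_0N\norm{p(\mvgs)-u}_2^2$ and a constant to $H_N$. Hence color symmetry persists at all temperatures for every $J_0<1/300$. We have not tried to optimize the constants.
\end{enumerate}
\end{rem}

\subsection{Ideas behind the proofs}
At low temperature neither the optimal Parisi path nor the value of $\cP(\beta)$ is known. We therefore use comparisons that hold for every number of levels of replica symmetry breaking. Fix $\gk=3$ and a profile $p$, and set
\begin{align}\label{eq:a}
M:=\tfrac32\norm{p-u}_2^2\in[0,1],\qquad s:=\min_xp_x,\qquad a:=1+\frac{2M}{1+3s}.
\end{align}

\step{Step 1: linearizing in the covariance.} Guerra's bound reduces the free energy of the profile $p$ to a one-site functional of a Gaussian field, which is anisotropic unless $p=u$. Once the law of the color is constrained, this functional is concave in the covariances of the field (Proposition~\ref{prop:concave}). We bound it by its tangent at an isotropic field.

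\step{Step 2: a correlation inequality.} The slope of the tangent involves the probabilities that two replicas take two given distinct colors $x,y$. We show that a suitable average of these probabilities over the levels, divided by $p_xp_y$, is smaller for more frequent colors (Proposition~\ref{prop:corr}). To see this we fold the field along a mirror line of the triangle of colors and apply the FKG inequality. The anisotropy can then be removed at the price of replacing $\beta$ by $\sqrt a\,\beta$.

\step{Step 3: the cost of imbalance in a gauge-invariant model.} The resulting functional is the free energy of a gauge-invariant three-state glass. In that model a ferromagnetic interaction can be disguised as a random rank-one spike of the disorder. A spike of strength $0.96$ cannot be reliably detected, so it leaves the free energy unchanged. It follows that the profile $p$ costs at least $0.96\,\beta M$ (Lemma~\ref{lem:spike}).

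\step{Step 4: comparing gain and cost.} Replacing $\beta$ by $\sqrt a\,\beta$ gains at most $(\sqrt a-1)\beta$ times a ground-state energy, which we bound by the Sudakov--Fernique inequality. Gain and cost are both linear in $\beta$. An elementary estimate shows that the cost is larger for every $p\ne u$.

\subsection{Related work}
The replica theory of the Potts glass was developed in~\cite{ES83,GKS85}. Panchenko~\cite{Pan18} expressed the free energy as a supremum over profiles of an infimum over matrix-valued paths, and Bates and Sohn~\cite{BS24} reduced the infimum at $u$ to scalar paths. Theorem~\ref{thm:symmetry} removes the supremum when $\gk=3$. Chen~\cite{Che25} showed that a sufficiently strong antiferromagnetic interaction enforces color symmetry. Without that interaction, Kim~\cite{Kim26} proved symmetry at high temperature and its failure at zero temperature for $\gk\ge56$. Dey and Kang~\cite{DK26} found the limit laws of the free energy, profile and overlap in Kim's high-temperature range. Their arguments control the profile through its annealed law, which is ferromagnetic at low temperature.

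For two colors, the concavity in Step~1 corresponds, up to a sign convention, to the convexity results of Chen, Issa and Mourrat~\cite{CIM26} for centered spins and of Boursier and Mourrat~\cite{BM26} at fixed magnetization. We need it for matrix-valued covariances and give a self-contained proof. Gauge-invariant Potts glasses go back to Nishimori and Stephen~\cite{NS83}. Yamaguchi~\cite{Yam15} observed by the replica method that their glass phase agrees with that of the usual model. The second-moment bound in Step~3 is the sub-Gaussian method for spiked matrices of Perry, Wein, Bandeira and Moitra~\cite{PWBM18}. Theorem~\ref{thm:super} is deduced from Theorem~\ref{thm:profile} by Chatterjee's interpolation~\cite{Cha09}, and Proposition~\ref{prop:five} uses the quadratic coupling of Guerra and Toninelli~\cite{GT02}.

\subsection{Notation}
Let $\cV\subset\dR^\gk$ be the space of vectors with zero sum and $\Pi$ the orthogonal projection onto it. Write $e_x$ for the coordinate vectors, $e_{xy}:=e_x-e_y$ and $\phi(x):=\sqrt\gk\,(e_x-u)$, so that $A_{ij}(\mvgs)=\phi(\sigma_i)\cdot\phi(\sigma_j)$. Matrices carry the Frobenius inner product $\langle\cdot,\cdot\rangle_F$. The overlap and the self-overlap are
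\begin{align*}
R(\mvgs,\mvgt):=\frac1N\sum_{i=1}^N\phi(\sigma_i)\phi(\tau_i)\tp
\quad\text{and}\quad
Q=Q(p):=\gk\,\Pi\diag(p)\Pi .
\end{align*}
Then $R(\mvgs,\mvgs)=Q(p(\mvgs))$, and
\begin{align}\label{eq:cov}
\E\big(H_N(\mvgs)H_N(\mvgt)\big)=\frac{\beta^2}2\big(N\norm{R}_F^2-(\gk-1)^2\big),
\qquad
\norm Q_F^2=\gk-1+\gk(\gk-2)\norm{p-u}_2^2 .
\end{align}
We write $D(\cdot\|\cdot)$ for relative entropy. If $\mvgs,\mvgt$ are independent and uniform given their profiles $p,p'$, and $q$ is a law on $[\gk]^2$ with these margins, the method of types gives~\cite[Lemma~2.5]{DK26}
\begin{align}\label{eq:types}
\pr\big((\sigma_i,\tau_i)_{i\le N}\text{ has empirical law }q\big)\le(N+1)^\gk e^{-ND(q\|p\otimes p')}.
\end{align}
On this event $R=\gk\big(q-p\otimes p'+(p-u)(p'-u)\tp\big)$.

\subsection{Organization}
Section~\ref{sec:onesite} treats the one-site functional for any number of colors. Section~\ref{sec:three} proves the correlation inequality and removes the anisotropy. Section~\ref{sec:gauge} studies the gauge-invariant model and proves Theorem~\ref{thm:profile}. Theorems~\ref{thm:symmetry} and~\ref{thm:super} are proved in Section~\ref{sec:full}. Appendix~\ref{sec:constants} contains two elementary inequalities, and Appendix~\ref{sec:five} proves Proposition~\ref{prop:five}.

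%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The one-site functional with a fixed profile}\label{sec:onesite}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Fix $k\ge0$ and levels $0=\zeta_0<\zeta_1<\dots<\zeta_k<\zeta_{k+1}=1$, and put $\mu_j:=\zeta_{j+1}-\zeta_j$. Let $C=(C_0,\dots,C_k)$ be positive semidefinite $\gk\times\gk$ matrices, and let $g_j\sim\N(0,C_j)$ be independent. For $z\in\dR^\gk$ define
\begin{align*}
\Phi_k(z):=\ln\sum_xe^{z_x},\qquad
\Phi_{j-1}(z):=\frac1{\zeta_j}\ln\E\big(e^{\zeta_j\Phi_j(z+g_j)}\big)\quad(1\le j\le k).
\end{align*}
For $\lambda\in\dR^\gk$ and a probability vector $p$, set
\begin{align*}
\Phi(C,\lambda):=\E\big(\Phi_0(\lambda+g_0)\big)
\quad\text{and}\quad
\Psi(C,p):=\inf_{\lambda\in\cV}\big(\Phi(C,\lambda)-\lambda\cdot p\big).
\end{align*}

\subsection{Tilted laws and first derivatives}
Let $\omega_j:=\nabla\Phi_j$, and define Markov operators by
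\begin{align*}
T_jf(z):=\E\big(e^{\zeta_j(\Phi_j(z+g_j)-\Phi_{j-1}(z))}f(z+g_j)\big),\qquad 1\le j\le k.
\end{align*}
Differentiating the recursion gives
\begin{align}\label{eq:rec}
\omega_{j-1}=T_j\omega_j,\qquad
\nabla^2\Phi_{j-1}=T_j\nabla^2\Phi_j+\zeta_j\big(T_j(\omega_j\omega_j\tp)-\omega_{j-1}\omega_{j-1}\tp\big).
\end{align}
By induction, $\omega_j$ is a probability vector with positive entries, and $\nabla^2\Phi_j$ is positive semidefinite with kernel $\dR\vone$. All derivatives of $\Phi_j$ of positive order are bounded, which justifies the differentiations below. Starting from $\nabla^2\Phi_k=\diag(\omega_k)-\omega_k\omega_k\tp$, we also obtain
\begin{align}\label{eq:hess}
\nabla^2\Phi_i+\zeta_i\omega_i\omega_i\tp=\diag(\omega_i)-\sum_{j\ge i}\mu_j\,T_{i+1}\cdots T_j(\omega_j\omega_j\tp).
\end{align}

Put $z_j:=\lambda+g_0+\dots+g_j$. Under the \emph{tilted law} $\pr^\star$, the vector $g_0$ keeps its Gaussian law, $(z_j)$ is a Markov chain with transitions $T_j$, and a color $\sigma$ is drawn from $\omega_k(z_k)$. The density of $(g_0,\dots,g_k,\sigma)$ with respect to the Gaussian law times counting measure is
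\begin{align}\label{eq:density}
\exp\Big(z_{k,\sigma}-\sum_{j=0}^k\mu_j\Phi_j(z_j)\Big).
\end{align}
Given $g_0,\dots,g_j$, the color has law $\omega_j(z_j)$. Its unconditional law is $\nabla_\lambda\Phi(C,\lambda)$.

Let $\pr^{(j)}$ be the law of two copies of this process that share $g_0,\dots,g_j$ and are conditionally independent given these variables. We mark the copies by superscripts $1,2$ and set
\begin{align*}
P_j(x,y):=\pr^{(j)}(\sigma^1=x,\ \sigma^2=y)=\E^\star\big(\omega_{j,x}(z_j)\,\omega_{j,y}(z_j)\big).
\end{align*}
The matrix $P_j$ is positive semidefinite and has positive entries.

\begin{lem}[Derivative in the covariances]\label{lem:derivative}
Let $p=\nabla_\lambda\Phi(C,\lambda)$. The derivative of $\Phi(\cdot,\lambda)$ in a symmetric direction $\dot C$ is
\begin{align}
d\Phi(\dot C)&=\frac12\sum_i\Big\langle\dot C_i,\ \diag(p)-\sum_{j\ge i}\mu_jP_j\Big\rangle_F\label{eq:d1}\\
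&=\frac12\sum_i\zeta_i\langle\dot C_i,\diag(p)\rangle_F
+\frac12\sum_{x<y}\sum_j\mu_jP_j(x,y)\sum_{i\le j}e_{xy}\tp\dot C_ie_{xy}.\label{eq:d2}
\end{align}
\end{lem}

\begin{proof}
Vary a single $C_i$. By the heat equation for the $i$-th Gaussian average and the chain rule through the earlier levels, the derivative of $\Phi$ is
\begin{align*}
\tfrac12\E^\star\big\langle\dot C_i,(\nabla^2\Phi_i+\zeta_i\omega_i\omega_i\tp)(z_i)\big\rangle_F .
\end{align*}
Now~\eqref{eq:hess} gives~\eqref{eq:d1}. For~\eqref{eq:d2}, use $\sum_{j\ge i}\mu_j=1-\zeta_i$ and $\diag(p)-P_j=\sum_{x<y}P_j(x,y)e_{xy}e_{xy}\tp$.
\end{proof}

Jensen's inequality gives $\Phi(C,\lambda)\ge\max_x\lambda_x$. Hence, if $p$ has positive entries, the infimum defining $\Psi(C,p)$ is attained at a unique $\lambda(C,p)\in\cV$, characterized by $\nabla_\lambda\Phi=p$. This point is continuous in $C$. By the implicit function theorem it is smooth where all $C_i$ are positive definite.

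\subsection{Concavity in the covariances}

\begin{prop}[Tangent bound]\label{prop:concave}
If $p$ has positive entries, then $\Psi(\cdot,p)$ is concave. For all positive semidefinite tuples $C,C'$,
\begin{align}\label{eq:tangent}
\Psi(C',p)\le\Psi(C,p)+d\Phi(C'-C),
\end{align}
where the derivative is taken at $(C,\lambda(C,p))$.
\end{prop}

A given change of covariance can be produced by many linear changes of the Gaussian vectors. Each choice bounds the second derivative by a sum of squared conditional means. We show that there is exactly enough freedom to make all these means vanish.

\begin{proof}
First let all $C_i$ be positive definite, and take $\lambda=\lambda(C,p)$. For symmetric $\dot C$ and $\nu\in\cV$, write
\begin{align*}
\cH(\dot C,\nu):=\frac{d^2}{d\eps^2}\Big|_{\eps=0}\Phi(C+\eps\dot C,\lambda+\eps\nu).
\end{align*}

\step{Step 1 (a formula for the Hessian).} Let $K=(K_0,\dots,K_k)$ be arbitrary $\gk\times\gk$ matrices, and set
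\begin{align*}
Y:=\nu+\sum_iK_iC_i^{-1}g_i,\qquad S_i:=K_iC_i^{-1}K_i\tp .
\end{align*}
The vector $g_i+\eps K_iC_i^{-1}g_i$ has covariance $C_i^\eps:=C_i+\eps(K_i+K_i\tp)+\eps^2S_i$. Thus $f(\eps):=\Phi(C^\eps,\lambda+\eps\nu)$ satisfies
\begin{align}\label{eq:chain}
f''(0)=\cH(K+K\tp,\nu)+2\,d\Phi(S).
\end{align}
On the other hand, $f=\E(X_0)$, where $X_k:=\Phi_k(z_k+\eps Y)$ and $X_{i-1}:=\zeta_i^{-1}\ln\E_{g_i}(e^{\zeta_iX_i})$. Let $V_{k+1}:=Y_\sigma$ and $V_i:=\E^\star(Y_\sigma\mid g_0,\dots,g_i)$ for $i\le k$. At $\eps=0$, downward induction gives $X_i'=V_i$ and
\begin{align*}
X_{i-1}''=\E^\star\big(X_i''+\zeta_i(V_i-V_{i-1})^2\,\big|\,g_0,\dots,g_{i-1}\big),\qquad 1\le i\le k+1,
\end{align*}
with $X_{k+1}'':=0$. Since $\zeta_i=\sum_{j<i}\mu_j$, orthogonality of martingale increments yields
\begin{align}\label{eq:second}
f''(0)=\sum_j\mu_j\E^\star\big((Y_\sigma-V_j)^2\big)
=\frac12\sum_j\mu_j\E^{(j)}\big((Y^1_{\sigma^1}-Y^2_{\sigma^2})^2\big).
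\end{align}
Let $m_j(x,y)$ and $v_j(x,y)$ be the mean and variance of $Y_x^1-Y_y^2$ under $\pr^{(j)}$ conditioned on $(\sigma^1,\sigma^2)=(x,y)$. Under the untilted Gaussian law with the same shared variables, its variance is
\begin{align*}
v_j^0(x,y):=\sum_i\big(S_i(x,x)+S_i(y,y)\big)-2\sum_{i\le j}S_i(x,y).
\end{align*}
By~\eqref{eq:d1}, $2\,d\Phi(S)=\frac12\sum_j\mu_j\sum_{x,y}P_j(x,y)v_j^0(x,y)$. Comparing~\eqref{eq:chain} with~\eqref{eq:second}, we get
\begin{align}\label{eq:H-formula}
\cH(K+K\tp,\nu)=\frac12\sum_j\mu_j\sum_{x,y}P_j(x,y)\big(m_j(x,y)^2+v_j(x,y)-v_j^0(x,y)\big).
\end{align}

\step{Step 2 (conditioning reduces the variance).} Under $\pr^{(j)}$ conditioned on $(\sigma^1,\sigma^2)=(x,y)$, the vectors $(g_i)_{i\le j}$ and $(g_i^1,g_i^2)_{i>j}$ have density proportional to $e^{-U}$ with respect to their Gaussian law, where
\begin{align*}
U=-z^1_{k,x}-z^2_{k,y}+\sum_{i<j}\mu_i\Phi_i(z_i)+(\mu_j+\zeta_{j+1})\Phi_j(z_j)
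+\sum_{i>j}\mu_i\big(\Phi_i(z_i^1)+\Phi_i(z_i^2)\big).
\end{align*}
This function is convex. Let $\Gamma$ be the block-diagonal covariance of the Gaussian law, and let $\ell$ be the gradient of the affine function $Y_x^1-Y_y^2$. The Brascamp--Lieb variance inequality~\cite[Theorem~4.1]{BL76} gives
\begin{align}\label{eq:BL}
v_j(x,y)\le\E^{(j)}\big(\ell\tp(\Gamma^{-1}+\nabla^2U)^{-1}\ell\,\big|\,\sigma^1=x,\sigma^2=y\big)\le\ell\tp\Gamma\ell=v_j^0(x,y).
\end{align}
The integrand is the maximum over $h$ of $2\ell\cdot h-h\tp\Gamma^{-1}h-h\tp\nabla^2U\,h$. So $v_j(x,y)=v_j^0(x,y)$ forces $h\tp\nabla^2U\,h=0$ for $h=\Gamma\ell$. Every $\Phi_i$ has a positive coefficient in $U$, and its Hessian has kernel $\dR\vone$. Hence in that case all partial sums of the blocks of $\Gamma\ell$ along either copy lie in $\dR\vone$, and so do the blocks themselves. For $j=0$ this says that
\begin{align}\label{eq:equality}
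v_0(x,y)=v_0^0(x,y)\quad\Longrightarrow\quad K_0\tp e_{xy}\in\dR\vone\ \text{ and }\ K_i\tp e_x\in\dR\vone\quad(1\le i\le k).
\end{align}

\step{Step 3 (removing the means).} Exchanging the copies shows that each $m_j$ is an antisymmetric matrix. The tuple $m=(m_0,\dots,m_k)$ is linear in $(K,\nu)$. Let $\cN$ be the space of pairs $(K,\nu)$ with every $K_i$ antisymmetric, $K_0\vone=0$ and $\nu\in\cV$.

We claim that $m$ is injective on $\cN$. If $(K,\nu)\in\cN$ has $m=0$, then~\eqref{eq:H-formula} and~\eqref{eq:BL} give
\begin{align*}
0\le\nu\tp\nabla_\lambda^2\Phi\,\nu=\cH(0,\nu)\le0 .
\end{align*}
Thus $\nu=0$, and $v_0(x,y)=v_0^0(x,y)$ for all $x,y$. Apply~\eqref{eq:equality}. For $i\ge1$, each row of $K_i$ is constant and has a zero diagonal entry, so $K_i=0$. Also $K_0\tp e_{xy}\in\cV\cap\dR\vone=\{0\}$ and $K_0\tp\vone=0$, so $K_0=0$. This proves the claim. Since
\begin{align*}
\dim\cN=k\binom\gk2+\binom{\gk-1}2+\gk-1=(k+1)\binom\gk2,
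\end{align*}
the map $m$ sends $\cN$ onto the space of all $(k+1)$-tuples of antisymmetric matrices.

Given a symmetric direction $\dot C$, we can therefore choose $(K',\nu)\in\cN$ such that $m$ vanishes at $(\dot C/2+K',\nu)$. Then $\cH(\dot C,\nu)\le0$ by~\eqref{eq:H-formula} and~\eqref{eq:BL}. Moreover,
\begin{align*}
\Psi(C+\eps\dot C,p)\le\Phi(C+\eps\dot C,\lambda+\eps\nu)-(\lambda+\eps\nu)\cdot p,
\end{align*}
where both sides are smooth in $\eps$ and agree at $\eps=0$. So the left side has first derivative $d\Phi(\dot C)$ and a nonpositive second derivative at $0$. This proves the proposition for positive definite tuples. In general, add $\delta I$ to all the matrices and let $\delta\downarrow0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison with an isotropic field}\label{sec:three}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
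From here to the end of Appendix~\ref{sec:constants}, we take $\gk=3$. To use~\eqref{eq:tangent} we need to compare the off-diagonal entries of the matrices $P_j$ when the field is isotropic.

\subsection{The correlation inequality}

\begin{prop}[Disagreement between replicas]\label{prop:corr}
Let $C_j=c_j\Pi$ with $c_j>0$, let $\lambda\in\cV$, and let $p=\nabla_\lambda\Phi(C,\lambda)$. For $x\ne y$ set
\begin{align*}
W_{xy}:=\sum_{j=0}^k\mu_j(c_0+\dots+c_j)P_j(x,y).
\end{align*}
If $p_1\ge p_2$, then $W_{13}/p_1\le W_{23}/p_2$. The same holds after any permutation of the colors.
\end{prop}

\begin{proof}
All $z_j$ lie in $\cV$, and the functions $\Phi_j$ and $\Phi(C,\cdot)$ are symmetric in the colors. Since $\Phi(C,\cdot)$ is strictly convex on $\cV$, the hypothesis implies $\lambda_1\ge\lambda_2$.

\step{Step 1 (reflection).} Let $\bar z$ be $z$ with its first two coordinates exchanged. Consider the cone of bounded functions $f$ on $\cV$ such that $f(\bar z)=-f(z)$, and $f(z)\ge0$ when $z_1\ge z_2$. If $\gamma_j$ is the density of $g_j$ on $\cV$, such a function satisfies
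\begin{align*}
T_jf(z)=e^{-\zeta_j\Phi_{j-1}(z)}\int_{w_1>w_2}e^{\zeta_j\Phi_j(w)}f(w)\big(\gamma_j(w-z)-\gamma_j(\bar w-z)\big)\,dw .
\end{align*}
The last factor is nonnegative when $z_1\ge z_2$, so $T_j$ preserves the cone. The cone contains $f_j:=\omega_{j,3}(\omega_{j,1}-\omega_{j,2})$, because $\Phi_j$ is symmetric and convex. By~\eqref{eq:hess},
\begin{align}\label{eq:mixed}
-(\partial_1-\partial_2)\partial_3\Phi_i=\zeta_if_i+\sum_{j\ge i}\mu_jT_{i+1}\cdots T_jf_j\ge0\qquad\text{on }\{z_1\ge z_2\}.
\end{align}

\step{Step 2 (integration by parts).} Write $z_j=(n_j-b_j/2,\,-n_j-b_j/2,\,b_j)$, with $z_{-1}:=\lambda$. Gaussian integration by parts in~\eqref{eq:density} gives
\begin{align*}
\E^\star\big(g_i\ind\{\sigma=x\}\big)=c_i\,\Pi\Big(p_xe_x-\sum_{j\ge i}\mu_jP_je_x\Big).
\end{align*}
The vector in parentheses has coordinate sum $\zeta_ip_x$. Take the third coordinate and sum over $i$. For $x\in\{1,2\}$ this gives
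\begin{align*}
\E^\star(b_k\mid\sigma=x)=\lambda_3-\frac13\sum_ic_i\zeta_i-\frac{W_{x3}}{p_x}.
\end{align*}
It therefore suffices to prove that $\E^\star(b_k\mid\sigma=1)\ge\E^\star(b_k\mid\sigma=2)$.

\step{Step 3 (folding).} Under the Gaussian law, $(n_j)$ and $(b_j)$ are independent random walks with step variances $c_j/2$ and $2c_j/3$, and $n_{-1}\ge0$. Write $n_j=\iota_jr_j$ with $r_j=|n_j|$, $\iota_j\in\{\pm1\}$ and $\iota_{-1}=1$. The value $\Phi_j(z_j)$ depends only on $(r_j,b_j)$, and we denote it by $F_j(r_j,b_j)$. Put $t_j:=2r_{j-1}r_j/c_j$. On $\{\sigma=1\}$ and $\{\sigma=2\}$ respectively, the factors of the Lebesgue density that involve the signs sum to
\begin{align*}
\sum_{\iota_0,\dots,\iota_k}\exp\Big(\sum_{j=0}^kt_j\iota_{j-1}\iota_j\pm\iota_kr_k\Big)
=2^{k+1}\big(1\pm\Theta(r)\big)\cosh r_k\prod_{j=0}^k\cosh t_j ,
\end{align*}
where $\Theta(r):=\tanh r_k\prod_j\tanh t_j$ is nondecreasing in each $r_j$. So the conditional laws of $(r,b)$ given $\sigma=1$ and given $\sigma=2$ are proportional to $(1+\Theta)\rho$ and $(1-\Theta)\rho$. Here $\rho$ is the probability density on $(0,\infty)^{k+1}\times\dR^{k+1}$ with
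\begin{align*}
\ln\rho=\mathrm{const}+\ln\cosh r_k-\frac{b_k}2
+\sum_{j=0}^k\Big(\ln\cosh t_j-\frac{r_{j-1}^2+r_j^2}{c_j}-\frac{3(b_j-b_{j-1})^2}{4c_j}-\mu_jF_j(r_j,b_j)\Big).
\end{align*}

\step{Step 4 (positive association).} All mixed second derivatives of $\ln\rho$ are nonnegative. For the pairs $(r_{j-1},r_j)$ this holds because $\ln\cosh$ is convex and increasing on $[0,\infty)$, and for $(b_{j-1},b_j)$ it is clear. For $(r_j,b_j)$, the relation $\sum_x\partial_x\Phi_j=1$ and~\eqref{eq:mixed} give
\begin{align*}
\partial_r\partial_bF_j=\tfrac32(\partial_1-\partial_2)\partial_3\Phi_j\le0 .
\end{align*}
The other mixed derivatives vanish. By the FKG inequality for densities~\cite{FKG71,KR80}, nondecreasing functions are positively correlated under $\rho$. Applied to $b_k$ and $\Theta$, this gives
\begin{align*}
\E^\star(b_k\mid\sigma=1)\ge\int b_k\,\rho\ge\E^\star(b_k\mid\sigma=2),
\end{align*}
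as required.
\end{proof}

\subsection{Removing the anisotropy}
Recall $M$ and $a$ from~\eqref{eq:a}, and note that $a\ge1+M$. For three colors,
\begin{align}\label{eq:Q}
\tr Q=2,\qquad\norm Q_F^2=2(1+M),\qquad e_{xy}\tp Qe_{xy}=3(p_x+p_y)\quad(x\ne y).
\end{align}

\begin{lem}[One-site comparison]\label{lem:isotropic}
For every probability vector $p$ on $[3]$ and all $c_0,\dots,c_k>0$,
\begin{align*}
\Psi\big((3c_jQ)_j,p\big)\le\Psi\big((3ac_j\Pi)_j,p\big)-(a-1-M)\sum_j\zeta_jc_j .
\end{align*}
\end{lem}

\begin{proof}
First let $p_1\ge p_2\ge p_3>0$. Apply~\eqref{eq:tangent} with $C_j=3ac_j\Pi$ and $C_j'=3c_jQ$, and let $W_{xy}$ be the quantities of Proposition~\ref{prop:corr} at $(C,\lambda(C,p))$. By~\eqref{eq:Q},
\begin{align*}
\langle C_j'-C_j,\diag(p)\rangle_F=c_j\langle Q-a\Pi,Q\rangle_F=-2c_j(a-1-M).
\end{align*}
Hence~\eqref{eq:d2} becomes
\begin{align*}
d\Phi(C'-C)=-(a-1-M)\sum_j\zeta_jc_j+\frac1{2a}\sum_{x<y}W_{xy}\big(3(p_x+p_y)-2a\big).
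\end{align*}
Proposition~\ref{prop:corr} gives
\begin{align*}
\frac{W_{12}}{p_1p_2}\le\frac{W_{13}}{p_1p_3}\le\frac{W_{23}}{p_2p_3},
\end{align*}
while the sums $p_x+p_y$ are in the opposite order. Chebyshev's sum inequality with weights $p_xp_y$, followed by Lemma~\ref{lem:a}, yields
\begin{align*}
\frac{3\sum_{x<y}W_{xy}(p_x+p_y)}{\sum_{x<y}W_{xy}}\le\frac{3\sum_{x<y}p_xp_y(p_x+p_y)}{\sum_{x<y}p_xp_y}\le2a .
\end{align*}
This proves the lemma when $p$ has positive entries.

For general $p$, use $p^\eps:=(1-\eps)p+\eps u$ and let $\eps\downarrow0$. The function $\Psi(C,\cdot)$ is finite, concave and upper semicontinuous on the simplex, so $\Psi(C,p^\eps)\to\Psi(C,p)$. By~\eqref{eq:d1}, $\Psi$ is Lipschitz in $C$ uniformly in $p$. Both sides therefore converge.
\end{proof}

\subsection{The bound for a fixed profile}
For levels $\zeta$ and numbers $0=q_{-1}<q_0<\dots<q_k=1$, put
\begin{align*}
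\Lambda(\zeta,q):=\sum_{j=1}^k\zeta_j(q_j^2-q_{j-1}^2)=1-\sum_{j=0}^k\mu_jq_j^2 ,
\end{align*}
and define the scalar Parisi value
\begin{align}\label{eq:G}
\cG(\beta,\lambda):=\inf_{k,\zeta,q}\Big\{\Phi\Big(\big(3\beta^2(q_j-q_{j-1})\Pi\big)_j,\lambda\Big)-\frac{\beta^2}2\Lambda(\zeta,q)\Big\}.
\end{align}
The formula of Bates and Sohn~\cite[Theorem~1.3 and Section~1.4]{BS24}, with their inverse temperature equal to $3\beta/\sqrt2$, states that
\begin{align}\label{eq:BS}
\cP(\beta)=\cG(\beta,0).
\end{align}
Their paths take the values $\frac q3\Pi+\frac19\vone\vone\tp$. The second summand only adds a centered multiple of $\vone$ to $g_0$, which does not change $\Phi$.

\begin{prop}[Reduction to scalar paths]\label{prop:reduction}
Let the disorder be Gaussian and let $p=\mvn/N$. For every $\lambda\in\cV$,
\begin{align*}
N^{-1}\E\ln Z_N^{(\mvn)}(\beta)\le\cG(\sqrt a\,\beta,\lambda)-\lambda\cdot p .
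\end{align*}
\end{prop}

\begin{proof}
Fix $\zeta$ and $q$, and put $c_j:=\beta^2(q_j-q_{j-1})$. We use Guerra's bound~\cite{Gue03,Pan18} with the matrix path $(q_jQ)_j$, and recall its proof. Let $(v_\alpha)_{\alpha\in\mathds N^k}$ be the Ruelle cascade with parameters $\zeta_1,\dots,\zeta_k$, and let $\alpha\wedge\alpha'$ be the length of the common prefix of two leaves. Take independent centered Gaussian processes $h_1,\dots,h_N$ and $y$, indexed by the leaves, with
\begin{align*}
\E\big(h_i(\alpha)h_i(\alpha')\tp\big)=\beta^2q_{\alpha\wedge\alpha'}Q,\qquad
\E\big(y(\alpha)y(\alpha')\big)=\tfrac12N\beta^2q_{\alpha\wedge\alpha'}^2\norm Q_F^2+2\beta^2 .
\end{align*}
By~\eqref{eq:cov}, on $\Sigma_N^{(\mvn)}\times\mathds N^k$ the covariance of $H_N(\mvgs)+y(\alpha)$ exceeds that of $\sum_i\phi(\sigma_i)\cdot h_i(\alpha)$ by
$\frac12N\beta^2\norm{R-q_{\alpha\wedge\alpha'}Q}_F^2$. This difference is nonnegative and vanishes on the diagonal. Gaussian interpolation gives
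\begin{align*}
\E\ln\sum_\alpha v_\alpha\sum_{\mvgs\in\Sigma_N^{(\mvn)}}e^{H_N(\mvgs)+y(\alpha)}
&\le\E\ln\sum_\alpha v_\alpha\sum_{\mvgs\in\Sigma_N^{(\mvn)}}e^{\sum_i\phi(\sigma_i)\cdot h_i(\alpha)}\\
&\le\E\ln\sum_\alpha v_\alpha\prod_{i=1}^N\sum_xe^{\phi(x)\cdot h_i(\alpha)+\lambda'_x}-N\lambda'\cdot p
\end{align*}
for every $\lambda'\in\cV$. Note that $(\phi(x)\cdot h)_x=\sqrt3\,h$ for $h\in\cV$. Evaluating the cascade averages by the usual recursion~\cite[Theorem~2.9]{Pan13} and minimizing over $\lambda'$, we obtain
\begin{align*}
N^{-1}\E\ln Z_N^{(\mvn)}(\beta)\le\Psi\big((3c_jQ)_j,p\big)-\frac{\beta^2}2(1+M)\Lambda(\zeta,q).
\end{align*}
Since $q_j\le1$, we have $\sum_j\zeta_jc_j\ge\frac12\beta^2\Lambda(\zeta,q)$. As $a\ge1+M$, Lemma~\ref{lem:isotropic} bounds the right side by
\begin{align*}
\Psi\big((3ac_j\Pi)_j,p\big)-\frac{a\beta^2}2\Lambda(\zeta,q)
\le\Phi\big((3ac_j\Pi)_j,\lambda\big)-\frac{a\beta^2}2\Lambda(\zeta,q)-\lambda\cdot p .
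\end{align*}
Take the infimum over $k$, $\zeta$ and $q$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The gauge-invariant model}\label{sec:gauge}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We estimate $\cG$ by realizing it as a free energy. Identify $\cV$ with $\dR^2$, and let $\phi(\mvgs):=(\phi(\sigma_i))_{i\le N}\in\dR^{2N}$. For a $2N\times2N$ matrix $G$ of independent standard Gaussians, set
\begin{align*}
X_N(\mvgs):=\frac1{2\sqrt N}\,\phi(\mvgs)\tp G\,\phi(\mvgs),
\qquad\text{so that}\qquad
\E\big(X_N(\mvgs)X_N(\mvgt)\big)=\frac N4(\tr R)^2 .
\end{align*}
The law of $X_N$ is unchanged when the colors are permuted separately at each site.

\subsection{The free energy}

\begin{lem}[Parisi formula]\label{lem:gauge}
For all $\beta>0$ and $\lambda\in\cV$,
\begin{align*}
\cG(\beta,\lambda)=\lim_{N\to\infty}\frac1N\E\ln\sum_{\mvgs\in\Sigma_N}\exp\Big(\beta X_N(\mvgs)+\sum_i\lambda_{\sigma_i}\Big).
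\end{align*}
\end{lem}

\begin{proof}
The covariance function $\xi(R):=\beta^2(\tr R)^2/4$ is convex, and $\xi(R(\mvgs,\mvgs))=\beta^2$ for every $\mvgs$. We apply the Parisi formula for convex vector spin glasses in the Hopf--Lax form given by Chen and Mourrat~\cite[Theorem~1.1 and the discussion following it]{CM25}, with $t=1/2$, $q=0$ and $q'=w/2$ in their notation. It states that the limit exists and equals
\begin{align}\label{eq:CM}
\frac{\beta^2}2+\inf_{k,\zeta,w}\Big\{\psi(w)+\frac12\sum_j\mu_j\xi^*(w_j)\Big\}.
\end{align}
Here $0=w_{-1}\le w_0\le\dots\le w_k$ are symmetric operators on $\cV$, and
\begin{align*}
\psi(w)&:=\Phi\Big(\big(3(w_j-w_{j-1})\big)_j,\ \big(\lambda_x-\tfrac12\phi(x)\tp w_k\phi(x)\big)_x\Big),\\
\xi^*(w_j)&:=\sup_{B\ge0}\big(\langle w_j,B\rangle_F-\xi(B)\big)=\beta^{-2}\norm{w_j}_{\mathrm{op}}^2 .
\end{align*}
We regard $w$ as the step path equal to $w_j$ on $[\zeta_j,\zeta_{j+1})$. By~\eqref{eq:d1}, the gradient of $\psi$ in $w_j$ is $-\frac32\mu_j\Pi P_j\Pi$, which is negative semidefinite with trace at least $-\mu_j$. In particular $\psi$ is Lipschitz in the $L^1$ norm of the path, which is why step paths suffice in~\eqref{eq:CM}.

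Put $q_j:=\beta^{-2}\norm{w_j}_{\mathrm{op}}$. Replacing each $w_j$ by the larger operator $\beta^2q_j\Pi$ preserves $\xi^*(w_j)=\beta^2q_j^2$ and does not increase $\psi$. On such scalar paths, the expression in braces has derivative at least $\beta^2\mu_j(q_j-1)$ in $q_j$. So we may replace $q_j$ by $\min(q_j,1)$. By continuity we may then assume $0<q_0<\dots<q_k=1$. For these paths $\frac12\phi(x)\tp w_k\phi(x)=\beta^2$, and~\eqref{eq:CM} becomes~\eqref{eq:G}.
\end{proof}

\subsection{Response to the field and to the temperature}
Fix $\theta:=0.96$, and note that $\theta^2=0.9216<\frac43\ln2$.

\begin{lem}[External field]\label{lem:spike}
For all $\beta>0$ and $\lambda\in\cV$,
\begin{align*}
\cG(\beta,\lambda)\le\cG(\beta,0)+\frac{\norm\lambda_2^2}{6\theta\beta}.
\end{align*}
\end{lem}

\begin{proof}
Assume $\lambda\ne0$ and put $v:=\lambda/\norm\lambda_2$. Let $O_1,\dots,O_N$ be independent and uniform among the three rotations of $\cV$ that permute the colors cyclically, and independent of $G$. Set $\eta:=(O_iv)_{i\le N}\in\dR^{2N}$ and
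\begin{align*}
G':=G+\theta N^{-1/2}\eta\eta\tp .
\end{align*}
Let $\mathcal L$ be the density of the law of $G'$ with respect to that of $G$. With $\eta'$ an independent copy of $\eta$,
\begin{align*}
\E\big(\mathcal L(G)^2\big)=\E\exp\big(\theta^2N^{-1}(\eta\cdot\eta')^2\big).
\end{align*}
The product $\eta\cdot\eta'$ is a sum of $N$ independent copies of a variable $B$ that equals $1$ with probability $1/3$ and $-1/2$ otherwise. The Kearns--Saul inequality~\cite{KS98,BK13} gives $\E(e^{tB})\le\exp(3t^2/(16\ln2))$ for all real $t$. Linearizing the square with a standard Gaussian $\chi$, we get
\begin{align*}
\E\big(\mathcal L(G)^2\big)\le\E\exp\Big(\frac{3\theta^2\chi^2}{8\ln2}\Big)=\Big(1-\frac{3\theta^2}{4\ln2}\Big)^{-1/2}<\infty .
\end{align*}
Let $F(G):=\ln\sum_{\mvgs}e^{\beta X_N(\mvgs)}$. The Gaussian Poincar\'e inequality gives $\var(F(G))\le\beta^2N$. By Cauchy--Schwarz,
\begin{align}\label{eq:same}
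\E F(G')-\E F(G)=\E\big(\mathcal L(G)(F(G)-\E F(G))\big)=O(\sqrt N).
\end{align}
The spike adds $\frac{\theta\beta}{2N}(\eta\cdot\phi(\mvgs))^2$ to the Hamiltonian. Relabel the colors at each site $i$ according to $O_i$. By gauge invariance,
\begin{align*}
\E F(G')=\E\ln\sum_{\mvgs}\exp\Big(\beta X_N(\mvgs)+\frac{\theta\beta}{2N}S(\mvgs)^2\Big),\qquad S(\mvgs):=\sum_iv\cdot\phi(\sigma_i).
\end{align*}
Finally, $\sum_i\lambda_{\sigma_i}=\norm\lambda_2S/\sqrt3\le\frac{\theta\beta}{2N}S^2+\frac{N\norm\lambda_2^2}{6\theta\beta}$. The claim follows from~\eqref{eq:same} and Lemma~\ref{lem:gauge}.
\end{proof}

\begin{lem}[Temperature]\label{lem:temperature}
Let $g\sim\N(0,\Pi)$. For all $\beta>0$, $\delta\ge0$ and $\lambda,\nu\in\cV$,
\begin{align*}
\cG(\beta+\delta,\lambda+\delta\nu)\le\cG(\beta,\lambda)+\delta\,\E\max_x\big(\phi(x)\cdot g+\nu_x\big).
\end{align*}
\end{lem}

\begin{proof}
The log-partition function in Lemma~\ref{lem:gauge} increases by at most $\delta\max_{\mvgs}(X_N(\mvgs)+\sum_i\nu_{\sigma_i})$. Let $X_N'(\mvgs):=\sum_i\phi(\sigma_i)\cdot g^{(i)}$, with independent copies $g^{(i)}$ of $g$. For $t:=\frac12\tr R(\mvgs,\mvgt)\le1$,
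\begin{align*}
\E\big((X_N(\mvgs)-X_N(\mvgt))^2\big)=2N(1-t^2)\le4N(1-t)=\E\big((X_N'(\mvgs)-X_N'(\mvgt))^2\big).
\end{align*}
By the Sudakov--Fernique inequality for processes with equal means~\cite[Theorem~2.2.3]{AT07}, the expected maximum does not decrease when $X_N$ is replaced by $X_N'$. For $X_N'$ the maximum splits over the sites.
\end{proof}

\subsection{Proof of the profile bound}
With $g\sim\N(0,\Pi)$, define
\begin{align}\label{eq:I}
\cI(p):=\inf_{\nu\in\cV}\Big\{\E\max_x\big(\phi(x)\cdot g+\nu_x\big)-\nu\cdot p\Big\}.
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Let $p=\mvn/N$, $\delta:=(\sqrt a-1)\beta$ and $\lambda:=3\theta\beta(p-u)$. Apply Proposition~\ref{prop:reduction} with the field $\lambda+\delta\nu$, then Lemma~\ref{lem:temperature}, and minimize over $\nu$. This gives
\begin{align*}
N^{-1}\E\ln Z_N^{(\mvn)}(\beta)\le\cG(\beta,\lambda)-\lambda\cdot p+\delta\,\cI(p).
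\end{align*}
Since $\norm\lambda_2^2/(6\theta\beta)-\lambda\cdot p=-\theta\beta M$, Lemma~\ref{lem:spike} and~\eqref{eq:BS} yield
\begin{align*}
N^{-1}\E\ln Z_N^{(\mvn)}(\beta)\le\cP(\beta)-\beta\big(\theta M-(\sqrt a-1)\cI(p)\big).
\end{align*}
By Lemma~\ref{lem:gap}, the last bracket is at least $\norm{p-u}_2^2/200$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The unconstrained model}\label{sec:full}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Color symmetry for general disorder}

\begin{proof}[Proof of Theorem~\ref{thm:symmetry}]
For a nonempty deterministic set $S\subseteq\Sigma_N$, let $F(S):=\ln\sum_{\mvgs\in S}e^{H_N(\mvgs)}$. Its first derivative in one coupling is at most $2\beta N^{-1/2}$ in absolute value, and its third derivative is $O(N^{-3/2})$. The Efron--Stein inequality gives $\var(F(S))\le2\beta^2N$. Replacing the couplings by Gaussians one at a time changes $\E F(S)$ by $O(\sqrt N)$, uniformly in $S$; this is the usual universality estimate, compare~\cite{CH06}.

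Let $S_\eps:=\{\mvgs:\norm{p(\mvgs)-u}_2\ge\eps\}$ for $\eps\ge0$, and assume that it is nonempty. It is a union of at most $(N+1)^2$ profile classes. For Gaussian disorder, Gaussian concentration shows that $\E F(S_\eps)$ exceeds the largest $\E\ln Z_N^{(\mvn)}$ among these classes by at most $O(\sqrt{N\ln N})$. Theorem~\ref{thm:profile} and~\eqref{eq:balanced} therefore give, for general disorder,
\begin{align*}
\frac1N\E F(S_\eps)\le\cP(\beta)-\frac{\beta\eps^2}{200}+o(1),
\qquad
\frac1N\E F(\Sigma_N)\ge\frac1N\E F\big(\Sigma_N^{(\mvn^*)}\big)=\cP(\beta)+o(1).
\end{align*}
Taking $\eps=0$ and using the variance bound proves (i). Since $\ln\varrho_{N,\beta}(S_\eps)=F(S_\eps)-F(\Sigma_N)$, Chebyshev's inequality proves (ii).

The maximizers of $H_N$ do not depend on $\beta$, and each has Gibbs weight at least $3^{-N}$. The first claim in (iii) follows from (ii) with $\beta\eps^2>400\ln3$. The second follows from $\max_SH_N\le F(S)\le\max_SH_N+N\ln3$, applied to $S=\Sigma_N$ and $S=\Sigma_N^{(\mvn^*)}$, by letting $N\to\infty$ and then $\beta\to\infty$.
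\end{proof}

\subsection{Superconcentration}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $J,J'$ be Gaussian disorder arrays with correlation $t\in[0,1]$. Write $\langle\cdot\rangle_t$ for the average over $(\mvgs,\mvgt)$ drawn from the product of the two Gibbs measures. We have $\norm R_F^2=N^{-2}\sum_{i,j}A_{ij}(\mvgs)A_{ij}(\mvgt)$. Expanding the Gibbs average of each $A_{ij}$ in Hermite polynomials gives
\begin{align*}
\E\big\langle\norm R_F^2\big\rangle_t=\sum_{l\ge0}a_{N,l}\,t^l,\qquad a_{N,l}\ge0,\qquad\sum_la_{N,l}\le4 .
\end{align*}
By the Gaussian covariance identity,
\begin{align*}
\var(\ln Z_N)\le\frac{\beta^2N}2\int_0^1\E\big\langle\norm R_F^2\big\rangle_t\,dt=\frac{\beta^2N}2\sum_l\frac{a_{N,l}}{l+1}.
\end{align*}
It suffices to show that $\E\langle\norm R_F^2\rangle_t\to0$ for one $t>0$, since then every $a_{N,l}$ tends to zero.

\step{Step 1 (independent disorders).} By Theorems~\ref{thm:profile} and~\ref{thm:symmetry}(i), the nonpositive variable $\ln\varrho_{N,\beta}(\Sigma_N^{(\mvn)})$ has mean at most $-\beta N\norm{p-u}_2^2/200+o(N)$, uniformly in $p=\mvn/N$. It is $O(\sqrt N)$-Lipschitz in the disorder. Gaussian concentration gives a constant $c>0$ such that
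\begin{align*}
\E\varrho_{N,\beta}\big(\Sigma_N^{(\mvn)}\big)\le\exp\big(-cN\norm{p-u}_2^4+o(N)\big).
\end{align*}
Under $\E\langle\cdot\rangle_0$ the two configurations are independent, and each is uniform given its profile. In the notation of~\eqref{eq:types}, Pinsker's inequality gives
\begin{align*}
\norm R_F^2\le36D(q\|p\otimes p')+9\norm{p-u}_2^4+9\norm{p'-u}_2^4 .
\end{align*}
There are polynomially many types. Hence $\E\langle e^{\gamma N\norm R_F^2}\rangle_0\le e^{o(N)}$ for some $\gamma\in(0,\beta^2)$.

\step{Step 2 (interpolation).} For $t\le\gamma/\beta^2$, let $f:=\exp((\gamma-\beta^2t)N\norm{R_{11}}_F^2)$, where $R_{ll'}:=R(\mvgs^l,\mvgt^{l'})$ for replicas $(\mvgs^l,\mvgt^l)$. Gaussian integration by parts gives
\begin{align*}
\frac d{dt}\E\langle f\rangle_t=\frac{\beta^2N}2\E\Big\langle f\,\big(\norm{R_{22}}_F^2-\norm{R_{11}}_F^2-\norm{R_{12}}_F^2-\norm{R_{21}}_F^2\big)\Big\rangle_t .
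\end{align*}
This is nonpositive, because $f$ is a nondecreasing function of $\norm{R_{11}}_F^2$ and $R_{22}$ is a conditionally independent copy of $R_{11}$. At $t=\gamma/(2\beta^2)$, Jensen's inequality now gives $\frac12\gamma N\E\langle\norm R_F^2\rangle_t\le o(N)$.
\end{proof}

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two inequalities on the simplex}\label{sec:constants}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $p$ be a probability vector on $[3]$, and let $M,s,a$ be as in~\eqref{eq:a}. We may assume that $p_3=s$, so that $0\le s\le1/3$.

\begin{lem}[Choice of $a$]\label{lem:a}
We have $3\sum_{x<y}p_xp_y(p_x+p_y)\le2a\sum_{x<y}p_xp_y$.
\end{lem}

\begin{proof}
Put $w:=p_1p_2$, $E_2:=\sum_{x<y}p_xp_y=w+s(1-s)$ and $E_3:=p_1p_2p_3=sw$. The left side equals $3E_2-9E_3$, and $M=1-3E_2$. So the claim is
\begin{align*}
4E_2(1-3E_2)-(1+3s)(E_2-9E_3)\ge0 .
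\end{align*}
For fixed $s$ this expression is concave in $w$, and $s(1-2s)\le w\le(1-s)^2/4$. It equals $6s(1-3s)^3\ge0$ at the left endpoint and $0$ at the right endpoint.
\end{proof}

\begin{lem}[Cost exceeds gain]\label{lem:gap}
With $\theta=0.96$ and $\cI$ as in~\eqref{eq:I},
\begin{align*}
\theta M-(\sqrt a-1)\cI(p)\ge\norm{p-u}_2^2/200 .
\end{align*}
\end{lem}

\begin{proof}
\emph{The cost.} Put $t:=3s/2$ and $y:=\frac12+t$. Then $M=y(a-1)$, so
\begin{align*}
M=(\sqrt a-1)\big(y+\sqrt{y^2+yM}\big).
\end{align*}
For fixed $s$, the quantity $M$ is smallest when $p_1=p_2$, which gives $M\ge(1-y)^2$. Hence
\begin{align*}
y^2+yM\ge\tfrac38+\tfrac34t+\tfrac12t^2+t^3\ge\tfrac38(1+t)^2 .
\end{align*}
Since $\sqrt{3/8}>0.612$, we obtain
\begin{align}\label{eq:cost}
M\ge(\sqrt a-1)(1.112+2.418\,s).
\end{align}

\emph{The gain.} Adding a constant to all coordinates of $\nu$ does not change the expression in~\eqref{eq:I}. So we may take $\nu=(0,0,-b)$ with $b:=3.3/\sqrt2<2.334$. Subtract the centered variable $\frac12(\phi(1)+\phi(2))\cdot g$ from each $\phi(x)\cdot g$. The three fields become $\pm\sqrt{3/2}\,\chi$ and $3\chi'/\sqrt2$, with $\chi,\chi'$ independent standard Gaussians. With $L(r):=\E((\chi'-r)_+)$, we get
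\begin{align*}
\cI(p)\le\sqrt{\frac3\pi}+\frac3{\sqrt2}\,\E L\Big(1.1+\frac{|\chi|}{\sqrt3}\Big)+bs .
\end{align*}
The function $L$ is log-concave, being the tail integral of a log-concave function. Moreover $L(1.1)<0.0687$ and $-L'(1.1)=\pr(\chi>1.1)>0.135>\sqrt3\,L(1.1)$. Therefore $L(1.1+r)\le0.0687\,e^{-\sqrt3\,r}$ for $r\ge0$. Using $\E(e^{-|\chi|})=2\sqrt e\,\pr(\chi>1)<0.524$ and $\sqrt{3/\pi}<0.9773$, we find
\begin{align}\label{eq:gain}
\cI(p)\le0.9773+0.0764+2.334\,s\le1.054+2.334\,s .
\end{align}

By~\eqref{eq:cost},~\eqref{eq:gain} and $s\le1/3$,
\begin{align*}
\theta M-(\sqrt a-1)\cI(p)\ge(\sqrt a-1)(0.0135-0.013\,s)\ge0.009\,(\sqrt a-1).
\end{align*}
Finally, $\sqrt a-1\ge\sqrt{1+M}-1\ge0.4M=0.6\norm{p-u}_2^2$, because $M\le1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Five or more colors}\label{sec:five}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

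\begin{proof}[Proof of Proposition~\ref{prop:five}]
The interval is nonempty because $(\gk-1)\ln(\gk-1)>\gk$ for $\gk\ge5$. Fix $\beta^2<\gamma<\gamma'<\alpha_c(\gk)$, and note that $\alpha_c(\gk)<1$. We claim that, for $p$ close enough to $u$, every law $q$ with both margins equal to $p$ satisfies
\begin{align}\label{eq:entropy}
D(q\|p\otimes p)\ge\tfrac12\gamma'\gk^2\norm{q-p\otimes p}_F^2 .
\end{align}
For $q$ in a small neighborhood of $u\otimes u$, this follows from Taylor's formula and $\gamma'<1$. For $p=u$ it holds for all $q$ with $\alpha_c(\gk)$ in place of $\gamma'$, by~\cite[Lemma~2.6]{DK26}. Compactness then gives~\eqref{eq:entropy} outside that neighborhood.

Let $p=\mvn/N$ be such a profile, and let $d:=\norm{p-u}_2$. Below, $C$ denotes constants that do not depend on $N$ or $p$. By~\eqref{eq:types} and~\eqref{eq:entropy}, two independent uniform configurations in $\Sigma_N^{(\mvn)}$ satisfy
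\begin{align*}
N^{-1}\ln\E\big(e^{\gamma N\norm R_F^2/2}\big)\le Cd^4+o(1).
\end{align*}
For $0\le b\le\beta$, let $\Delta(b):=N^{-1}(\ln\E Z_N^{(\mvn)}(b)-\E\ln Z_N^{(\mvn)}(b))$, and let $\langle\cdot\rangle$ be the two-replica Gibbs average on $\Sigma_N^{(\mvn)}$ at inverse temperature $b$. Two applications of Jensen's inequality and~\eqref{eq:cov} give
\begin{align*}
\frac{\gamma-\beta^2}2\E\big\langle\norm R_F^2\big\rangle
\le\frac1N\E\ln\big\langle e^{(\gamma-\beta^2)N\norm R_F^2/2}\big\rangle
\le2\Delta(b)+Cd^4+o(1).
\end{align*}
Integration by parts gives $\Delta'(b)\le\frac b2\E\langle\norm R_F^2\rangle$, and $\Delta(0)=0$. By Gr\"onwall's inequality, $\Delta(\beta)\le Cd^4+o(1)$. By Stirling's formula and~\eqref{eq:cov},
\begin{align*}
\frac1N\ln\E Z_N^{(\mvn)}(\beta)=\ln\gk+\frac{\beta^2(\gk-1)}4+\frac\gk2\Big(\frac{(\gk-2)\beta^2}2-1\Big)d^2+O(d^3)+o(1).
\end{align*}
The first two terms bound $\cP(\beta)$ from above, by Jensen's inequality, and the coefficient of $d^2$ is positive. Choosing profiles for which $d$ tends to a small positive number gives $\liminf_NN^{-1}\E\ln Z_N(\beta)>\cP(\beta)$.
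\end{proof}

\end{document}
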